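\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem*{Theorem*}{Theorem}

\newcommand\FF{{\mathbb F}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\cO{{\mathcal O}}
\newcommand\cB{{\mathcal B}}
\newcommand\cE{{\mathcal E}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cS{{\mathcal S}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\dfn{\bf}

\begin{document}
\pagestyle{plain}

\title{Counting two-dimensional mod $p$ representations on the generic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be the fundamental group of the generic curve of genus $g\geq 2$
in characteristic $p>4g-4$. For every $q=p^f$ we count the homomorphisms
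from $\pi$ to $SL_2(\FF_q)$, $GL_2(\FF_q)$ and $PGL_2(\FF_q)$. The answer is
a combination of traces of the $f$th powers of explicit matrices, whose
entries are polynomials in $p$.

These representations are periodic points of Frobenius pull-back, which is
only a rational self-map of the moduli space of bundles. We show that no
cycle of the associated correspondence meets the indeterminacy locus,
because each passage through that locus makes the field of definition of the
bundle less inseparable. The Lefschetz number of the correspondence therefore
counts representations, and we compute it from a degree bound in equivariant
cohomology.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

\subsection{The group $\pi$}

Fix an integer $g\geq 2$ and an odd prime $p$. Let $K$ be a separable closure
of the function field of a connected \'etale chart of $\mathcal M_g$ over
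$\overline\FF_p$, and let $k$ be an algebraic closure of $K$. The {\dfn generic
curve} $X$ is the tautological curve over $k$, and $\pi$ is its \'etale
fundamental group. Homomorphisms from $\pi$ are always assumed continuous.

Grothendieck's specialization map presents $\pi$ as a quotient of the
profinite completion of a surface group, and the kernel is poorly understood
\cite{PS}. As $\pi$ is finitely generated, it is determined by the numbers
$|\Hom(\pi,G)|$ for finite groups $G$. If $p\nmid |G|$ these are the same as
in characteristic zero. If $p$ divides $|G|$, finding them amounts to
counting the $G$-covers with good reduction, which is an open problem in general.

Groups with a normal Sylow $p$-subgroup and abelian quotient can be handled
by the theorem of Nakajima and Zhang \cite{Na,Zh} that abelian covers of $X$
are ordinary. For nonsolvable groups, Bouw and Wewers \cite{BW} used stable
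reduction to count certain covers of the line with four branch points, and
Bouw and Osserman \cite{BO} obtained further counts of this kind. That method
needs a Sylow $p$-subgroup of order $p$. For linear groups over
$\overline\FF_p$, Ducrohet and Mehta \cite{DM} proved that representations are
dense in the moduli space of bundles, and Li and Tian \cite{LT} counted
Frobenius-periodic bundles in genus one, where $\pi$ is abelian.

Here we solve the problem for $SL_2(\FF_q)$, $GL_2(\FF_q)$ and $PGL_2(\FF_q)$,
for all $q=p^f$, when $p>4g-4$. The Sylow $p$-subgroup is $(\ZZ/p)^f$, and we
know of no earlier count in genus $g\geq 2$ with $f>1$. In genus two the
answer is the following (section \ref{sec:low}).

\begin{Theorem*}
If $g=2$ and $p\geq 5$, then for every $q=p^f$
$$ \frac{|\Hom(\pi,SL_2(\FF_q))|}{q^3-q}
 = \left(\frac{p^6+2p^4}{3}\right)^{f} + q^4-3q^3+q^2-q+1 .$$
\end{Theorem*}

In characteristic zero the left side is asymptotic to $q^6$. So the proportion
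of representations with good reduction is asymptotic to
$(\frac13+\frac{2}{3p^2})^f$, and tends to $0$ as $f$ grows.

\subsection{The operators $T_h$}\label{ssec:T}

For $h\geq 0$ let $R_h := \QQ[a,z,c]/(c^{h+1})$, graded by
$\deg a=\deg z=1$ and $\deg c=3$. We define two subspaces of $R_h$.

The first is the ideal $I_h := (\zeta_h,\zeta_{h+1},\zeta_{h+2})$, where
$\zeta_0=1$,
$$ \zeta_{n+1}=\alpha\zeta_n+n^2\beta\zeta_{n-1}+2n(n-1)\gamma\zeta_{n-2},$$
and
\begin{equation}\label{eq:abc}
 \alpha=-4a-2z,\qquad \beta=4z^2,\qquad \gamma=-8c .
\end{equation}

The second is the {\dfn window} $W_h$. It consists of the $w\in R_h$ such that
for every $d\in\ZZ$, the element $w(dz-\theta,\,z,\,z^2\theta)$ of
$\QQ[z,\theta]/(\theta^{h+1})$ has degree in $z$ less than
$$ n_h(d):=\begin{cases} h+2d & \text{if } d\geq 0,\\
                         h-1-2d & \text{if } d<0.\end{cases}$$
In each degree of $R_h$, only finitely many $d$ impose a condition.

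We will see in corollary \ref{cor:split} that $R_h=W_h\oplus I_h$. Let $\Psi$
be the automorphism
$$ \Psi:\quad a\mapsto p^2a,\qquad z\mapsto pz,\qquad c\mapsto p^4c $$
of $R_h$, and let $T_h:W_h\to W_h$ be $\Psi$ followed by the projection along
$I_h$. This is a square matrix of size $2\binom{h+2}{3}$ whose entries are
polynomials in $p$. For $q=p^f$ put
$$ \nu_g(q):=\sum_{j=0}^{g-1}(-1)^j
 \left(\binom{2g}{j}-\binom{2g}{j-2}\right) q^{2j}\,\Tr\big(T_{g-j}^{\,f}\big).$$

The central statement of the paper is theorem \ref{thm:main}:

\begin{Theorem*}
Let $p>4g-4$ and $q=p^f$. For any character $\chi:\pi\to\FF_q^\times$, the
number of homomorphisms $\pi\to GL_2(\FF_q)$ with determinant $\chi$ is
$$ q^g(q-1)^{2g}+q(q-1)\,\nu_g(q). $$
\end{Theorem*}

Theorem \ref{thm:pgl} gives the count for $PGL_2(\FF_q)$. The shape of the
formula has an immediate consequence.

\begin{Corollary}
For $p>4g-4$, the series
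$$ \exp\sum_{f\geq 1}|\Hom(\pi,SL_2(\FF_{p^f}))|\,\frac{t^f}{f} $$
is a rational function of $t$. For fixed $g$ and $f$, the number
$|\Hom(\pi,SL_2(\FF_{p^f}))|$ is a polynomial in $p$ in this range.
\end{Corollary}

This may be compared with Drinfeld's count of two-dimensional $l$-adic
representations \cite{Dr}, which also has the form of a Lefschetz number
\cite{De}.

\subsection{Periodic points}

By \cite{Ka,LS}, representations over $\FF_q$ correspond to vector bundles
that are isomorphic to their $f$th Frobenius pull-back. Pull-back has zero
differential, so its periodic points are simple, and one would like to count
them by a trace formula. The obstacle is that pull-back can destroy stability.
It gives only a rational self-map of the moduli space, and a cycle of the
associated correspondence could pass through the indeterminacy locus without
coming from a representation. The degree of this map was computed in genus two
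by Osserman \cite{Os} and Lange and Pauly \cite{LP}, and in higher genus by
Kondo and Wakabayashi \cite{KW} and Zhang \cite{SZ}. A count of periodic points
requires more: control of all iterates, and the action on all of cohomology.

To rule out the unwanted cycles we attach to a bundle $E$ an integer
$\iota(E)$, which measures how inseparable its field of definition is over
$K$. It never increases along the correspondence, and it drops at each point of
indeterminacy (proposition \ref{prop:drop}). The starting point is the pairing
between a second fundamental form and the Kodaira--Spencer class, which is
familiar from Mochizuki's theory of indigenous bundles \cite{Mo} and from work
on isomonodromy \cite{BHH}.

To compute the trace we lift cohomology classes from the moduli space to the
stack of all bundles, where pull-back is an honest morphism. The correct lift
is singled out by a degree bound on each unstable stratum. Bounds of this kind
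are taken from the theory of windows \cite{Te,HL} and of stable envelopes
\cite{MO}.

The hypothesis $p>4g-4$ enters only in section \ref{sec:fields}. We expect the
formulas to hold for all odd $p$, and check them for $q=3$ in section
\ref{sec:low}, but we do not prove this. Our argument does not extend to
higher rank.

Section \ref{sec:fields} studies the invariant $\iota$, and section
\ref{sec:moduli} the cohomology of the moduli space. The two are combined in
section \ref{sec:count} to give the main theorem. The remaining sections
work out genus two and three, and treat $PGL_2$.

Throughout, $F$ is the absolute Frobenius, $\omega$ is the canonical bundle of
$X$, and $x\in X(K)$ is a fixed base point. Cohomology of varieties and stacks
over $k$ is \'etale cohomology with coefficients in $\QQ_2$, with Tate twists
trivialized.

\section{Fields of definition}\label{sec:fields}

In this section $p>4g-4$, and a {\dfn field} means a subfield of $k$ that is
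finite over $K$. Every field is separably closed, and purely inseparable over
$K$.

\subsection{Inseparability and quadratic differentials}

For a field $K'$ put
$$ \iota(K'):=\dim_{K'}\Omega_{K'/K}. $$
Adjoining $s$ elements to $K'$ raises $\iota$ by at most $s$. Any point of
$X(k)$ becomes rational over $K'$ after adjoining one element, namely the value
of an \'etale coordinate at that point. For a vector bundle $E$ on $X$, let
$\iota(E)$ be the least value of $\iota(K')$ over the fields $K'$ over which
$E$ can be defined.

Tensor the sequence of absolute differentials
$$ 0\to \cO\otimes\Omega_{K'}\to\Omega_{X_{K'}}\to\omega\to 0 $$
with $\omega$. The connecting homomorphism is the Kodaira--Spencer map
$$ H^0(X_{K'},\omega^2)\to H^1(X_{K'},\omega)\otimes\Omega_{K'}=\Omega_{K'} .$$
Let $Q(K')$ be its kernel. Thus $Q(K')$ consists of the quadratic differentials
that lift to sections of $\omega\otimes\Omega_{X_{K'}}$.

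For $K'=K$ this map is an isomorphism, because $X$ is generic. In general it is
therefore identified with the natural map $K'\otimes_K\Omega_K\to\Omega_{K'}$.
Both sides have dimension $3g-3$ and the cokernel is $\Omega_{K'/K}$, so
\begin{equation}\label{eq:dimQ}
 \dim Q(K')=\iota(K').
\end{equation}
Also $Q(K'')\subseteq Q(K')$ whenever $K''\subseteq K'$.

\begin{Lemma}\label{lem:points}
Let $x_1,\ldots,x_s\in X(k)$, and let $K''=K(x_1,\ldots,x_s)$. No nonzero
element of $Q(K'')$ vanishes at all of the $x_i$.
\end{Lemma}

\begin{proof}
Let $K_0=K\cdot (K'')^p$. This is the common kernel of the $K$-derivations of
$K''$, and $[K'':K_0]=p^v$ where $v=\iota(K'')$.

We first show that $Q(K'')\subseteq K''\otimes_K\Omega_K$ is defined over
$K_0$. If $\partial$ is a $K$-derivation of $K''$, the Lie derivative along
$\partial$ acts on $\Omega_{K''}$ and sends $y\,du$ to $(\partial y)\,du$ for
$y\in K''$, $u\in K$. So $Q(K'')$ is stable under $\partial\otimes 1$. Fix a
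basis of $\Omega_K$ and take the basis of $Q(K'')$ in reduced echelon form.
Applying $\partial\otimes1$ to one of its vectors gives an element of $Q(K'')$
with all pivot coordinates zero, hence gives zero. So these vectors have
coordinates in $K_0$.

Let $K_i=K_0(x_1,\ldots,x_i)$. Each $K_i$ is generated over $K_{i-1}$ by one
element whose $p$th power lies in $K_0$. Since $K_s=K''$, exactly $v$ of these
steps have degree $p$, and the others are trivial.

Let $Q_i\subseteq Q(K'')$ be the subspace vanishing at $x_1,\ldots,x_i$. It is
defined over $K_i$. If $K_i\neq K_{i-1}$, then $x_i$ lies over a closed point of
$X_{K_{i-1}}$ of degree $p>\deg\omega^2$. No nonzero quadratic differential
defined over $K_{i-1}$ can vanish there, so $\dim Q_i<\dim Q_{i-1}$ unless
$Q_{i-1}=0$. As $\dim Q_0=v$ by (\ref{eq:dimQ}), we get $Q_s=0$.
\end{proof}

\subsection{Subbundles of a Frobenius pull-back}

The bundle $F^*E$ has a canonical connection $\nabla$. A line subbundle
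$M\subset F^*E$ is {\dfn horizontal} if $\nabla$ preserves it. By Cartier
descent this happens exactly when $M=F^*M_0$ for a line subbundle
$M_0\subset E$.

\begin{Proposition}\label{prop:sub}
Let $E$ have rank two and trivial determinant. Let $M\subset F^*E$ be a line
subbundle of degree $\geq 0$ that is not horizontal, and let $r=h^1(M^{-2})$.
Then the line bundle $M$ can be defined over a field $K''$ with
$$ \iota(K'')\leq\iota(E)-r. $$
\end{Proposition}

\begin{proof}
Define $E$ over a field $K'$ with $\iota(K')=\iota(E)$. Then $F^*E$ and
$\nabla$ are defined over $K'$.

We may assume that the inclusion $M\subset F^*E$ is too. Indeed, if
$M^2\not\cong\cO$ then $H^0(M^{-2})=0$. So $M$ is a reduced isolated point of the
geometric Quot scheme of $F^*E$, and is rational over the separably closed field
$K'$. If $M^2\cong\cO$, then the line bundle $M$ is defined over $K$, and $F^*E$
is semistable, so every nonzero $s\in\Hom(M,F^*E)$ is a subbundle. The
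quadratic map $s\mapsto s\wedge\nabla s$ is not identically zero. It is
therefore nonzero at some $s$ defined over the infinite field $K'$, and we use
that embedding.

Let $b\in H^0(X_{K'},M^{-2}\omega)$ be the second fundamental form of $M$. It
is nonzero, and its divisor $D$ has degree at most $2g-2<p$. Every closed point
of $X_{K'}$ has degree a power of $p$, so the points of $D$ are rational over
$K'$. Let $K''\subseteq K'$ be the field they generate. We have
$M^2\cong\omega(-D)$, and squaring is \'etale on the Picard scheme, so $M$ is
defined over $K''$.

The connection $\nabla$ is the reduction of an absolute connection
$F^*E\to F^*E\otimes\Omega_{X_{K'}}$, which kills the pull-backs of local
sections of $E$. Hence $b$ lifts to a section of
$M^{-2}\otimes\Omega_{X_{K'}}$. Multiplying this lift by the sections of
$M^2\omega$, we find that
$$ H^0(\omega^2(-D))=b\cdot H^0(M^2\omega)\subseteq Q(K'). $$
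This subspace has dimension $r$ by Serre duality. By lemma \ref{lem:points} it
meets $K'\otimes_{K''}Q(K'')$ only in $0$. Now (\ref{eq:dimQ}) gives
$\iota(K')\geq r+\iota(K'')$.
\end{proof}

As a first application we recover the case of \cite{Na,Zh} that we need.

\begin{Corollary}\label{cor:ordinary}
For every character $\chi:\pi\to\FF_q^\times$, there are exactly $q^g$
cocycles of $\pi$ with values in $\FF_q(\chi)$.
\end{Corollary}

\begin{proof}
Let $L$ be a line bundle of finite order prime to $p$, and $N$ a square root of
it. Both are defined over $K$. Suppose that a nonzero class in $H^1(L)$ is
killed by $F^*:H^1(L)\to H^1(L^p)$, and let $0\to N\to E\to N^{-1}\to 0$ be the
corresponding extension. The class matters only up to a scalar, so
$\iota(E)\leq h^1(L)-1$.

A splitting of $F^*E$ gives a subbundle $M\cong N^{-p}$. It is not horizontal,
since otherwise it would descend to a splitting of $E$. Proposition
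\ref{prop:sub} then gives $\iota(E)\geq h^1(L^p)=h^1(L)$, a contradiction.

So Frobenius acts bijectively on $H^1(L_\chi)$, where $L_\chi$ is the line
bundle of $\chi$. By the Artin--Schreier sequence, $H^1(\pi,\FF_q(\chi))$ has
dimension $h^1(L_\chi)$ over $\FF_q$. This is $g$ for trivial $\chi$ and $g-1$
otherwise. The coboundaries have dimension $0$ and $1$ respectively.
\end{proof}

\subsection{Cycles}

A {\dfn pointed bundle} is a pair $e=(E,\ell)$, where $E$ is a rank two bundle
on $X$ with trivial determinant and $\ell$ is a line in the fiber $E_x$. A {\dfn
map} $e\to e'$ is a homomorphism $E\to E'$ carrying $\ell$ into $\ell'$. We call
$e$ {\dfn stable} if every line subbundle $N\subset E$ has $\deg N\leq 0$, with
strict inequality when $N_x=\ell$. This is parabolic stability for a small
weight. Write $\Phi e:=(F^*E,F^*\ell)$.

\begin{Proposition}\label{prop:drop}
Let $e=(E,\ell)$ and $e'=(E',\ell')$ be stable, and let $\phi:\Phi e\to e'$ be a
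nonzero map. Then $\iota(E')\leq\iota(E)$, and the inequality is strict if
$\phi$ is not an isomorphism.
\end{Proposition}

\begin{proof}
If $\det\phi\neq 0$, then $\phi$ is an isomorphism, and any field of definition
of $E$ is one of $E'$. Otherwise $M=\ker\phi$ is a line subbundle, of degree
$m$ say, and $\phi$ embeds $M^{-1}$ in $E'$. The saturation of the image is
$N=M^{-1}(D')$ for an effective divisor $D'$ of some degree $j$. Stability of
$e'$ gives $0\leq j\leq m$.

Suppose that $M=F^*M_0$ is horizontal. Stability of $e$ forces $m=0$ and
$(M_0)_x\neq\ell$. Then $j=0$, and $\phi$ carries $F^*\ell$ onto $N_x$. So
$N_x=\ell'$ with $\deg N=0$, against the stability of $e'$. Hence $M$ is not
horizontal. Let $r$ and $K''$ be as in proposition \ref{prop:sub}.

We have $h^1(N^2)\leq r-j$. For $j=0$ this is an equality. For $j\geq 1$ we have
$m\geq1$ and $r=g-1+2m$, while
$$ h^1(N^2)\leq g+2(m-j)=r+1-2j. $$

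To define $E'$ over an extension of $K''$, adjoin $j$ elements to define $D'$.
Then adjoin at most $h^1(N^2)-1$ elements to define, up to a scalar, the class
of $0\to N\to E'\to N^{-1}\to 0$. (None are needed if the class is zero, and
$h^1(N^2)\geq 1$.) Therefore
$$ \iota(E')\leq\iota(K'')+r-1<\iota(E). \qedhere$$
\end{proof}

\begin{Theorem}\label{thm:cycles}
Let $\eta$ be a line bundle with $\eta^2\cong\cO$. Let $e_0,\ldots,e_{f-1}$ be
stable, and put $e_f=e_0\otimes\eta$. If there are nonzero maps
$\Phi e_i\to e_{i+1}$ for $0\leq i<f$, then all of them are isomorphisms.
\end{Theorem}

\begin{proof}
Since $\eta$ is defined over $K$, the invariant $\iota$ takes the same value at
$e_0$ and at $e_f$. Apply proposition \ref{prop:drop} at each step.
\end{proof}

\section{The moduli space and the window}\label{sec:moduli}

\subsection{Tautological classes}

Let $\cB$ be the stack of pointed bundles with trivialized determinant,
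rigidified by the scalars $\pm1$. Rigidification does not affect its
cohomology. Let $P\subset\cB$ be the open substack of stable objects.

A pointed bundle $(E,\ell)$ is stable exactly when $\ker(E\to E_x/\ell)$ is a
stable bundle. This makes $P$ a ${\mathbb P}^1$-bundle over the moduli space
$\cN$ of stable bundles with fixed determinant of odd degree. In particular $P$
is a smooth projective variety of dimension $3g-2$.

Let $\cE$ be the universal bundle and $\epsilon_1,\ldots,\epsilon_{2g}$ a
symplectic basis of $H^1(X)$. Define classes on $\cB$ by
$$ z=c_1(\ell),\qquad -c_2(\cE)=z^2+2\psi+2a\,[x],\qquad
 \psi=\sum_i\psi_i\epsilon_i,\qquad \psi^2=-2c\,[x]. $$
The cohomology of the stack of $SL_2$-bundles is freely generated by the
K\"unneth components of $c_2$ (see \cite{AB}, and \cite{HS} in positive
characteristic). Since $\cB$ is a ${\mathbb P}^1$-bundle over that stack,
\begin{equation}\label{eq:free}
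 H^*(\cB)=\QQ_2[a,z]\otimes\Lambda(\psi_1,\ldots,\psi_{2g})
 =\bigoplus_{j=0}^g\Lambda^j_0\otimes R_{g-j}.
\end{equation}
Here we used the Lefschetz decomposition of the exterior algebra with respect
to $c$. The primitive part $\Lambda^j_0$ has dimension
$\binom{2g}{j}-\binom{2g}{j-2}$ and lies in cohomological degree $3j$.

The cohomology of $\cN$ is generated by the classes defined by
$c_2(\operatorname{End}\mathcal U)=2\alpha[x]+4\psi'-\beta$, where $\mathcal U$
is a universal bundle, and one sets $\psi'^2=\gamma[x]$. By
\cite[proposition 2.5 and theorem 3.1]{KN},
$$ H^*(\cN)=\bigoplus_j\Lambda^j_0\otimes
 \QQ[\alpha,\beta,\gamma]/(\zeta_{g-j},\zeta_{g-j+1},\zeta_{g-j+2}). $$
The invariant part of this presentation is also due to Zagier, Baranovsky, and
Siebert and Tian. It holds over $k$ because $X$, $\cN$ and $\mathcal U$ lift to
characteristic zero.

The kernel of $\cE\to\cE_x/\ell$ has $c_1=-[x]$ and $c_2=c_2(\cE)-z[x]$. So on
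$P$ we have $\psi'=-2\psi$, and $\alpha,\beta,\gamma$ are given by
(\ref{eq:abc}). As $H^*(P)$ is free over $H^*(\cN)$ with basis $1,z$, we obtain
\begin{equation}\label{eq:HP}
 H^*(P)=\bigoplus_{j=0}^{g}\Lambda^j_0\otimes R_{g-j}/I_{g-j}.
\end{equation}

\subsection{Unstable strata}

For $d\in\ZZ$ let $Z_d=\Pic^d(X)\times B{\mathbb G}_m$. Let $\cL$ be the
Poincar\'e bundle normalized at $x$, twisted by the tautological character. The
pointed bundle $(\cL\oplus\cL^{-1},\cL_x)$ defines a map $Z_d\to\cB$. We have
$$ c_1(\cL)=z+\tau+d[x],\qquad \tau=\sum_i\tau_i\epsilon_i,\qquad
 \tau^2=-2\theta[x], $$
and $H^*(Z_d)=\Lambda(\tau_1,\ldots,\tau_{2g})[z]$. Since
$-c_2(\cL\oplus\cL^{-1})=c_1(\cL)^2$, restriction to $Z_d$ is given by
\begin{equation}\label{eq:restrict}
 z\mapsto z,\qquad a\mapsto dz-\theta,\qquad \psi_i\mapsto z\tau_i,\qquad
 c\mapsto z^2\theta .
\end{equation}

Let $W\subset H^*(\cB)$ be the space of classes whose restriction to each $Z_d$
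has degree in $z$ less than $n_g(d)$. The map (\ref{eq:restrict}) respects the
Lefschetz decompositions, and contributes a factor $z^j$ on $\Lambda^j_0$.
Because $n_g(d)-j=n_{g-j}(d)$, it follows that
\begin{equation}\label{eq:W}
 W=\bigoplus_{j=0}^g\Lambda^j_0\otimes W_{g-j}.
\end{equation}

\begin{Lemma}\label{lem:inj}
Restriction $W\to H^*(P)$ is injective.
\end{Lemma}

\begin{proof}
We follow the argument of \cite{AB}. An unstable pointed bundle has a unique
line subbundle $N$ that violates stability. Put $d=\deg N$ if $N_x=\ell$, and
$d=-\deg N$ otherwise. This defines the Harder--Narasimhan strata $\cS_d$.

The stratum $\cS_d$ is smooth, with normal space $H^1(N^{-2}(-x))$ for $d\geq0$
and $H^1(N^{-2})$ for $d<0$. So its codimension is $n_g(d)$. The map
$Z_d\to\cS_d$ is an isomorphism on cohomology, and ${\mathbb G}_m$ acts on the
normal bundle with weight $\pm2$. Hence the Euler class of the normal bundle is
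$(\pm2z)^{n_g(d)}$ plus terms of lower degree in $z$.

The numbers $n_g(d)$ are distinct, and the union $\cB_m$ of $P$ with the strata
of codimension at most $m$ is open. Suppose that $w\in W$ vanishes on
$\cB_{m-1}$, and let $n_g(d)=m$. On $\cB_m$, the class $w$ is the push-forward
of some $v\in H^*(\cS_d)$. Its restriction to $Z_d$ is $v$ times the Euler
class, which has degree at least $m$ in $z$ unless $v=0$. So $w$ vanishes on
$\cB_m$.

By induction, if $w$ vanishes on $P$ then it vanishes on every $\cB_m$. The
complement of $\cB_m$ has codimension greater than $m$, so $w=0$.
\end{proof}

\subsection{The closure of the diagonal}

Let $\overline\Delta\subset\cB\times P$ be the closure of the diagonal of $P$.
It has codimension $3g-2$. By semicontinuity, there is a nonzero map $e\to e'$
for every point $(e,e')$ of $\overline\Delta$.

\begin{Proposition}\label{prop:diag}
The class $[\overline\Delta]$ lies in $W\otimes H^*(P)$.
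\end{Proposition}

\begin{proof}
Fix $d$ and write $n=n_g(d)$, $m=|d|$. Let $Y\subset\Pic^d(X)\times P$ be the
closed set of pairs $(L,e')$ that admit a nonzero map
$(L\oplus L^{-1},L_x)\to e'$. We claim that
\begin{equation}\label{eq:dimY}
 \dim Y\leq g+n-1 .
\end{equation}

Since $e'=(E',\ell')$ is stable, such a map kills the destabilizing summand. It
therefore embeds the other summand, which has degree $-m$, in $E'$. Write the
image as $N(-D')$, with $N$ a subbundle and $D'$ effective of degree $j\geq0$.
The stack of pairs $N\subset E'$ with trivialized determinant and
$\deg N=j-m$ has dimension $2g-2+2(m-j)$. Stable objects have finite
automorphism groups there, so together with $D'$ these data depend on at most
$2g-2+2m-j$ parameters.

If $d\geq 0$, the line $\ell'$ adds one parameter, and the total is at most
$2g-1+2m=g+n-1$. If $d<0$, the embedded summand is $L$, whose fiber must map
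into $\ell'$. Either $\ell'=N_x$, or $x\in D'$, and the latter condition removes
one parameter. The total is at most $2g-2+2m=g+n-1$. This proves
(\ref{eq:dimY}).

The restriction of $[\overline\Delta]$ to $Z_d\times P$ is supported on
$Y\times B{\mathbb G}_m$. So its coefficient of $z^i$ comes from
$H_Y^{2(3g-2-i)}(\Pic^d(X)\times P)$. By (\ref{eq:dimY}) the codimension of $Y$
exceeds $3g-2-n$, so this group vanishes for $i\geq n$.
\end{proof}

\begin{Corollary}\label{cor:split}
Restriction $W\to H^*(P)$ is an isomorphism, with inverse
$$ s(u)=\operatorname{pr}_{\cB*}\big([\overline\Delta]\cdot
 \operatorname{pr}_P^*u\big). $$
Consequently $R_h=W_h\oplus I_h$ for all $h$.
\end{Corollary}

\begin{proof}
The map $s$ lands in $W$ by proposition \ref{prop:diag}, and $s(u)|_P=u$ because
$\overline\Delta$ meets $P\times P$ in the diagonal. Lemma \ref{lem:inj} gives
the first claim. The second follows from (\ref{eq:HP}) and (\ref{eq:W}), applied
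in any genus $g\geq h$; this section has not used the bound on $p$.
\end{proof}

\section{Periodic points and representations}\label{sec:count}

\subsection{The trace formula}

Pulling back a family on $X\times S$ by the absolute Frobenius of $X\times S$
commutes with base change in $S$. So $\Phi$ is a $k$-morphism $\cB\to\cB$. Its
differential vanishes, since the Frobenius of $X\times\operatorname{Spec}
k[t]/(t^2)$ factors through $X$.

Frobenius pull-back multiplies $c_i$ by $p^i$. Thus $\Phi^*$ multiplies $z$ by
$p$, and multiplies $a$ and the $\psi_i$ by $p^2$. In other words,
\begin{equation}\label{eq:Phi}
 \Phi^*=p^{2j}\otimes\Psi\quad\text{on }\Lambda^j_0\otimes R_{g-j}.
\end{equation}

\begin{Theorem}\label{thm:periodic}
Let $p>4g-4$, and let $\eta^2\cong\cO$. The number of $e\in P$ with
$\Phi^fe\cong e\otimes\eta$ is $\nu_g(p^f)$.
\end{Theorem}

\begin{proof}
Let $\kappa\in H^*(P\times P)$ be the pull-back of $[\overline\Delta]$ along
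$\Phi\times1:P\times P\to\cB\times P$. As a correspondence it acts on $H^*(P)$
by
$$ T(u)=\operatorname{pr}_{1*}(\kappa\cdot\operatorname{pr}_2^*u)
 =\big(\Phi^*s(u)\big)\big|_P. $$
By corollary \ref{cor:split} and (\ref{eq:Phi}), $T$ is the direct sum of the
operators $p^{2j}\otimes T_{g-j}$ on $\Lambda_0^j\otimes W_{g-j}$. Tensoring
with $\eta$ fixes the generators $a,z,\psi_i$, so it acts trivially on $H^*(P)$.

Write $(e_0,\ldots,e_{f-1})$ for a point of $P^f$ and put $e_f=e_0\otimes\eta$.
Let $\kappa_i$ be the pull-back of $\kappa$ by $(e_i,e_{i+1})$. The K\"unneth
formula gives
\begin{equation}\label{eq:lef}
 \int_{P^f}\kappa_0\cdots\kappa_{f-1}
 =\sum_i(-1)^i\Tr\big(T^f\,|\,H^i(P)\big)=\nu_g(p^f).
\end{equation}

The integrand is supported on the closed set $C\subset P^f$ where nonzero maps
$\Phi e_i\to e_{i+1}$ exist for all $i$. By theorem \ref{thm:cycles}, $C$ lies
in $U^f$, where $U=P\cap\Phi^{-1}(P)$, and is the fixed locus of
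$$ U^f\to P^f,\qquad (e_0,\ldots,e_{f-1})\mapsto
 (\Phi e_{f-1}\otimes\eta,\ \Phi e_0,\ \ldots,\ \Phi e_{f-2}). $$
Over $U^f$, the integrand with its supports is the intersection class of the
graph of this map with the diagonal. The map has zero differential, so that
intersection is transverse. Hence $C$ is finite, and (\ref{eq:lef}) equals
$|C|$.

Finally, $\Phi$ takes unstable objects to unstable ones. So if
$\Phi^fe\cong e\otimes\eta$ with $e$ stable, then every $\Phi^ie$ with
$i\leq f$ is stable, and $(e,\Phi e,\ldots,\Phi^{f-1}e)\in C$. Every point of
$C$ arises in this way.
\end{proof}

\subsection{The main theorem}

We use the equivalence of \cite[proposition 4.1.1]{Ka} and \cite{LS}:
representations $\rho$ of $\pi$ over $\FF_q$ correspond to vector bundles
$E_\rho$ on $X$ with an isomorphism $\varphi:(F^f)^*E_\rho\to E_\rho$. The
representation space is the set of $\varphi$-fixed vectors in the fiber at $x$.
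Its $\FF_q$-lines correspond to the $\varphi$-stable lines in that fiber.

\begin{Theorem}\label{thm:main}
Let $p>4g-4$ and $q=p^f$. For any character $\chi:\pi\to\FF_q^\times$, the
number $H_\chi$ of homomorphisms $\pi\to GL_2(\FF_q)$ with determinant $\chi$ is
$$ H_\chi=q^g(q-1)^{2g}+q(q-1)\,\nu_g(q). $$
\end{Theorem}

\begin{proof}
Consider the pairs $(\rho,\ell)$ with $\det\rho=\chi$ and
$\ell\in{\mathbb P}^1(\FF_q)$ not invariant under $\rho$. We count them in two
ways.

A representation with determinant $\chi$ that preserves a given line is
specified by the character on that line, for which there are $(q-1)^{2g}$
choices, and by a cocycle. By corollary \ref{cor:ordinary} there are $q^g$
choices of cocycle. So the number of pairs is
$$ (q+1)\big(H_\chi-q^g(q-1)^{2g}\big). $$

The group $PGL_2(\FF_q)$ acts freely on the pairs. Indeed, a matrix that
commutes with $\rho$ and has $\ell$ as an eigenline has some
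$\rho(\sigma)\ell\neq\ell$ as a second eigenline with the same eigenvalue. It
remains to show that there are $\nu_g(q)$ orbits, since
$|PGL_2(\FF_q)|=q(q-1)(q+1)$.

Choose $\xi$ with $\xi^2\cong L_\chi$ and put $\eta=\xi^{q-1}$, so that
$\eta^2\cong\cO$. For any $\rho$ with determinant $\chi$ and any
$\ell\in{\mathbb P}^1(\FF_q)$, the pointed bundle
$e=(E_\rho\otimes\xi^{-1},\ell)$ satisfies $\Phi^fe\cong e\otimes\eta$.

The bundle $E_\rho$ becomes trivial on a finite \'etale Galois cover. There a
line subbundle of degree $\geq0$ must be constant. So $E_\rho$ has no line
subbundle of positive degree, and those of degree zero are given by the
$\rho$-invariant lines in $k^2$. Hence $e$ is stable if and only if $\ell$ is
not invariant.

Conversely, let $e$ be stable with $\Phi^fe\cong e\otimes\eta$. Then
$e\otimes\xi$ carries an isomorphism $\varphi$ preserving $\ell$. As $e$ has
only scalar automorphisms, $\varphi$ is unique up to a scalar. Every scalar is a
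$(q-1)$st power, so the choice does not affect the isomorphism class of the
resulting pair $(\rho,\ell)$. The determinant of $\rho$ is $\chi$, because a
character is determined by its line bundle. So the orbits are in bijection with
the points counted in theorem \ref{thm:periodic}.
\end{proof}

\section{Genus two and three}\label{sec:low}

It is convenient to replace $c$ by $\delta=c+az^2$. Under (\ref{eq:restrict}) it
goes to $dz^3$, and $\Psi\delta=p^4\delta$.

The space $W_1$ has basis $1,a$, so $\Tr T_1^f=1+q^2$.

For $h=2$ one finds $I_2=(z^2+2az+2a^2,\ \delta+2a^3,\ a^4)$, and $W_2$ has the
basis
$$ 1,\quad z,\quad a,\quad az,\quad a^2,\quad a^3+a^2z,\quad a^3-\delta,\quad
 (a+z)(a^3-\delta). $$
Modulo $I_2$ we have $a^3-\delta\equiv3a^3$ and
$\Psi(a^3-\delta)\equiv(p^6+2p^4)a^3$. In this way $T_2$ is seen to be
triangular, with diagonal entries
$$ 1,\ p,\ p^2,\ p^3,\ p^4,\ p^5,\ \lambda,\ p\lambda,\qquad
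 \lambda=\frac{p^6+2p^4}{3}. $$
Substituting $\nu_2(q)=\Tr T_2^f-4q^2(1+q^2)$ in theorem \ref{thm:main} gives the
first theorem of the introduction. The number $\lambda/p^3$ is the degree of the
generalized Verschiebung found in \cite{Os,LP}.

For $h=3$ the ideal is
$$ I_3=(2\delta+4a^3+6a^2z+6az^2+3z^3,\ \ a^4+2a\delta,\ \ a^5-z^2\delta). $$
It contains $\delta^2+2a^6$, $a^4z^2+2a^6$ and $a^7$. The elements
$$ a^4-a\delta,\qquad 2a^5-5a^2\delta+3z^2\delta,\qquad
 a^6-5a^3\delta+9az^2\delta-5\delta^2 $$
lie in $W_3$, and are congruent to multiples of $a^4$, $a^5$ and $a^6$. They are
eigenvectors of $T_3$, with eigenvalues
$$ \mu_4=\frac{2p^8+p^6}{3},\qquad \mu_5=\frac{4p^{10}+5p^8+6p^6}{15},\qquad
 \mu_6=\frac{2p^{12}+5p^{10}+38p^8}{45}. $$
Solving the remaining linear conditions gives the full spectrum of $T_3$:
$$ \begin{array}{c|l@{\qquad\quad}c|l}
 \text{degree}&\text{eigenvalues}&\text{degree}&\text{eigenvalues}\\ \hline
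 0&1&4&p^5,\ p^6,\ p^7,\ \mu_4\\
 1&p,\ p^2&5&p^8,\ p\mu_4,\ \mu_5\\
 2&p^2,\ p^3,\ p^4&6&p\mu_5,\ \mu_6\\
 3&p^4,\ p^4,\ p^5,\ p^6&7&p\mu_6
\end{array} $$

\begin{Corollary}
If $g=3$ and $p\geq 11$, then for every $q=p^f$
\begin{align*}
 \frac{|\Hom(\pi,SL_2(\FF_q))|}{q^3-q}
 ={}&\mu_4^f+\mu_5^f+\mu_6^f-6q^2\lambda^f\\
 &+q^7-5q^6+10q^5-4q^4+5q^3-5q^2+1 .
\end{align*}
\end{Corollary}

The case $q=3$ is outside the range of our theorems, but it can be counted by
hand, and so provides a test. We have $SL_2(\FF_3)=Q_8\rtimes\ZZ/3$. Of the
$3^{2g}-1$ nontrivial maps from the surface group to $\ZZ/3$, exactly $3^g-1$
factor through $\pi$. Their lifts to $SL_2(\FF_3)$ involve only a further
$2$-group cover, so they are the same as in characteristic zero. There, all
nontrivial maps have equally many lifts, since the mapping class group permutes
them transitively.

Let $A$ and $B$ be the numbers of homomorphisms from the surface group to $Q_8$
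and to $SL_2(\FF_3)$. We conclude that
$$ |\Hom(\pi,SL_2(\FF_3))|=A+\frac{B-A}{3^g+1}. $$
Frobenius' character formula gives $(A,B)=(2176,\,53376)$ for $g=2$ and
$(133120,\,25479168)$ for $g=3$. The resulting counts are $24\cdot304$ and
$24\cdot43264$, which are the values of our two formulas at $q=3$.

\section{Projective representations}

Let $R_h'\subset R_h$ be the subring generated by $a$, $z^2$ and $c$. Define
$I'_h$ in the same way as $I_h$, but with $\alpha=-4a$. Define $W'_h$ in the same
way as $W_h$, but with $d$ running over $\frac12,\frac32,\ldots$ and the bound
$h-1+2d$. Let $T'_h$ and $\nu'_g(q)$ be obtained from these as in section
\ref{ssec:T}. The proof below includes the fact that $R'_h=W'_h\oplus I'_h$.

\begin{Theorem}\label{thm:pgl}
For $p>4g-4$ and $q=p^f$,
$$ |\Hom(\pi,PGL_2(\FF_q))|=|\Hom(\pi,SL_2(\FF_q))|+(q^3-q)\,\nu'_g(q). $$
\end{Theorem}

\begin{proof}
By Lang's theorem, projective representations correspond to
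${\mathbb P}^1$-bundles ${\mathbb P}(E)$ equipped with an isomorphism to their
$f$th Frobenius pull-back. We separate them by the parity of $\deg E$.

If the degree is even, take $\det E$ trivial. Then $(F^f)^*E\cong E\otimes\eta$
for some $\eta$ with $\eta^2\cong\cO$. Twisting $E$ by a $(q-1)$st root of $\eta$
shows that the representation lifts to $GL_2(\FF_q)$. Conversely, those that
lift have even degree, and each has $(q-1)^{2g}$ lifts. By theorem
\ref{thm:main} they number $|\Hom(\pi,SL_2(\FF_q))|$.

If the degree is odd, take $\det E=\cO(x)$. Since ${\mathbb P}(E)$ is trivialized
by an \'etale cover, $E$ is semistable, hence stable. Put
$\Phi E=F^*E\otimes\cO(\frac{1-p}{2}x)$. The stack of stable
${\mathbb P}^1$-bundles of odd degree is the quotient of $\cN$ by the group of
$\eta$ with $\eta^2\cong\cO$. Counting the fixed points of $\Phi^f$ on it, with
automorphisms, shows that the number of odd homomorphisms is
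$$ (q^3-q)\cdot 2^{-2g}\sum_{\eta}
 \big|\{E\in\cN:\Phi^fE\cong E\otimes\eta\}\big| .$$
We claim that each term of the sum equals $\nu'_g(q)$. This follows from the
proof of theorem \ref{thm:periodic} with the line $\ell$ omitted, after two
adjustments.

First, let $\Phi E\to E'$ be a map of rank one, with $E,E'\in\cN$. Its kernel
$M$ has degree at least $1$. The corresponding subbundle of $F^*E$ has degree
greater than $p/2$, so it is not horizontal. The proof of proposition
\ref{prop:sub} applies with $M^{-2}$ replaced by the bundle $M^{-2}(x)$, which
has negative degree; here we use that $x$ is defined over $K$. In proposition
\ref{prop:drop} the extension class lies in $H^1(M^{-2}(x+2D'))$, of dimension
$r-2j$. So theorem \ref{thm:cycles} holds for $\cN$.

Second, on the stack of bundles with determinant $\cO(x)$, define the generators
by $-\frac14c_2(\operatorname{End}\cE)=z^2+2\psi+2a[x]$. Then (\ref{eq:free}) and
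(\ref{eq:HP}) hold with $R'$, $I'$ and $\cN$ in place of $R$, $I$ and $P$, and
(\ref{eq:Phi}) is unchanged. The unstable strata correspond to the bundles
$L\oplus L^{-1}(x)$ with $\deg L=d+\frac12\geq1$. They have codimension
$n=g-1+2d$, and restriction is again given by (\ref{eq:restrict}). The parameter
count in proposition \ref{prop:diag} becomes $2g-2+2d-j\leq g+n-1$, which is
(\ref{eq:dimY}). So lemma \ref{lem:inj}, proposition \ref{prop:diag} and
corollary \ref{cor:split} hold as before.
\end{proof}

For example, $W'_1$ is spanned by $1$, and $W'_2$ has the basis $1$, $a$,
$4a^2-z^2$, $4a^3-az^2+2c$. Modulo $I'_2$ we have $z^2\equiv-4a^2$ and
$c\equiv8a^3$. This gives
$$ \nu'_2(q)=\left(\frac{p^6+5p^4}{6}\right)^f
 +\left(\frac{p^4+p^2}{2}\right)^f-3q^2+1 .$$

\end{document}
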